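# On the rigidity of invariant convex surfaces in real projective space.

Claude

*Autonomous unpublished manuscript*

**Abstract:** Let $M$ be a compact, properly convex, real projective $3$-manifold with holonomy $\Gamma\subseteq\mathrm{SL}(4,\mathbb R)$, whose boundary is convex but otherwise arbitrary. Using the Kähler identities of a tube domain, we show that if an infinitesimal bending of the lifted boundary is equivariant with respect to an affine deformation of $\Gamma$ in $\mathbb R^{3,3}$, then the deformation is trivial, and so is the bending away from the flat pieces of the boundary. When the boundary is smooth and strongly convex, or polyhedral, we deduce that every prescribed strain is realised by a unique affine deformation.

The first-order rigidity of convex boundaries in hyperbolic, Minkowski and anti de Sitter geometry is thus a single projective phenomenon, which requires neither an invariant metric nor any regularity of the boundary.

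**Classification AMS:** 53C24, 52A15, 57N16, 53C50

## 1 - Overview.

Let $M$ be a compact $3$-manifold with boundary. The Weyl problem asks for a metric of constant curvature on $M$, with convex boundary, which induces a prescribed metric on $\partial M$. For hyperbolic metrics with smooth, strongly convex boundary, Labourie proved existence in [12] and Schlenker proved uniqueness in [18]. The main step towards uniqueness is *infinitesimal rigidity*: every first-order deformation which preserves the boundary metric is trivial. Mixed boundary data were studied by Chen & Schlenker in [4]. In [6], Dular & Schlenker extended infinitesimal rigidity to smooth, weakly convex boundaries and to convex cores, and proved Thurston's conjecture on the induced metric.

The Minkowski problem of this type was solved for metrics of constant curvature by Fillastre & Smith in [8], by minimising a convex functional over Teichmüller space. It was then solved for variable curvature by Smith in [20], and for polyhedral surfaces by Fillastre & Prosanov in [7]. Uniqueness in the anti de Sitter case, which [8] records as open, was recently obtained for smooth, strongly convex boundaries by Prosanov, Schlenker & Smith in [17]. For polyhedral boundaries in hyperbolic and anti de Sitter geometry, Prosanov proved rigidity under additional hypotheses in [15] and [16].

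All of these geometries are subgeometries of real projective geometry, and it has been known since Darboux and Sauer that infinitesimal bendings are projective objects (c.f. [11]). When $M$ is a ball, this reduces every case to Pogorelov's theorem on closed convex surfaces (c.f. [14]). When the fundamental group is infinite, however, each geometry has required its own argument. For example, [18] and [17] use the ambient metric, in quite different ways, to control the deformation near the limit set, whilst [6] rests on a riemannian integration by parts.

In this paper we show that no ambient metric is needed. We prove infinitesimal rigidity for every compact, properly convex, projective $3$-manifold, whatever its topology, its holonomy and the regularity of its boundary. For the fundamental group of a surface of genus $\mathfrak g$, the holonomies concerned fill an open subset of dimension $30\mathfrak g-30$ of the character variety of $\mathrm{SL}(4,\mathbb R)$, in which the hyperbolic and anti de Sitter holonomies have dimension $12\mathfrak g-12$. The result is of first order, and does not by itself yield global uniqueness of constant curvature metrics. Nor does it contain the theorem of [6] on convex cores, whose deformation fields need not be Lipschitz.

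The proof never mentions the limit set. We send the boundary to infinity by means of Vinberg's metric, and show that a bending extends to the interior with a strain which is square integrable up to a logarithmic divergence. We then conclude by a vanishing theorem. Kähler identities for Hessian metrics are due to Koszul and Shima (c.f. [19]). They were used for the $L^2$-cohomology of convex cones by Akagawa in [1], and for the flat cohomology of convex projective $4$-manifolds by Tamburelli in [21]. The idea of deriving a spectral gap from a bounded primitive is that of Donnelly, Fefferman and Gromov (c.f. [9]). Our contribution lies in bringing these methods to bear on the boundary.

## 2 - Definitions and statement of results.

Denote $V:=\mathbb R^4$, and let $\langle\cdot,\cdot\rangle$ be the pairing of $V^*$ with $V$. Consider a triple $(C,\Sigma,\Gamma)$ where

(1) $C\subseteq V$ is a non-empty, open, convex cone whose closure contains no line;

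(2) $\Sigma$ is a relatively open union of rays in $\partial C\setminus\{0\}$; and

(3) $\Gamma\subseteq\mathrm{SL}(V)$ preserves $C$ and $\Sigma$, and acts freely, properly discontinuously and cocompactly on the space of rays of $C\cup\Sigma$.

We call the quotient $M:=(C\cup\Sigma)/(\Gamma\times\mathbb R_+)$ a *compact convex projective manifold*. It is aspherical, with fundamental group $\Gamma$ and boundary $\Sigma/(\Gamma\times\mathbb R_+)$. A point of $\Sigma$ is said to be *flat* whenever one of its neighbourhoods in $\Sigma$ lies in a hyperplane.

**Remark 2.1.** Every torsion-free, projective Anosov subgroup of $\mathrm{SL}(V)$ which preserves a properly convex open cone is the holonomy of such a manifold, for example of a closed uniform neighbourhood of its convex core. These subgroups are stable under small deformations (c.f. [5]).

Let $\mathfrak m:=\Lambda^2V^*$ be the space of skew-symmetric maps $A:V\to V^*$, which we call *motions*. The natural action of $\mathrm{SL}(V)$ on $\mathfrak m$ preserves the Pfaffian, which identifies $\mathfrak m$ with $\mathbb R^{3,3}$. An *affine deformation* of $\Gamma$ is given by a map $\tau:\Gamma\to\mathfrak m$ such that
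$$
\tau(\gamma\eta)=\tau(\gamma)+\gamma\cdot\tau(\eta).\tag{1}
$$
It is *trivial* whenever it has the form $\tau_A(\gamma):=A-\gamma\cdot A$ for some motion $A$. Affine deformations modulo trivial ones constitute $H^1(\Gamma,\mathfrak m)$.

A *field* over $\Sigma$, over $C$, or over their union, is a locally Lipschitz map $v$ into $V^*$ such that, for all $x$ and all $t>0$,
$$
v(tx)=tv(x)\qquad\text{and}\qquad\langle v(x),x\rangle=0.\tag{2}
$$
It is *$\tau$-equivariant* whenever, for all $\gamma\in\Gamma$,
$$
v(\gamma x)=\gamma\cdot v(x)+\tau(\gamma)\gamma x.\tag{3}
$$
Its *strain* is the quadratic form
$$
\varepsilon(v):=\langle dv,dx\rangle,\tag{4}
$$
which is defined over almost every tangent space. The strain of an equivariant field is $\Gamma$-invariant. A *bending* is a field over $\Sigma$ whose strain vanishes almost everywhere. For example, every motion $A$ defines the $\tau_A$-equivariant bending $x\mapsto Ax$.

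**Remark 2.2.** Suppose that $\Gamma$ preserves a non-degenerate, symmetric bilinear form $q$, and that $\Sigma$ is the cone over a surface in $\{q(x,x)=\pm1\}$. Then $\mathfrak m$ identifies with $\mathfrak{so}(q)$, and $\tau$ is a first-order variation of the holonomy. A first-order variation $\dot x$ of the surface gives the field $v:=q(\dot x,\cdot)$, and $2\varepsilon(v)$ is the variation of the induced metric. This covers compact hyperbolic manifolds with convex boundary, as well as compact convex slabs in globally hyperbolic anti de Sitter spacetimes.

**Remark 2.3.** In the setting of [8], let $K_+,K_-\subseteq\mathbb R^{2,1}$ be the convex sets bounded by the lifts of two convex Cauchy surfaces, one in each component of the spacetime. Let $C$ be the interior of the convex cone in $\mathbb R^{2,1}\oplus\mathbb R$ generated by $K_+\times\{1\}$ and $(-K_-)\times\{-1\}$. This joins $K_+$ to $K_-$ along the hyperbolic plane at infinity, and yields a manifold $M$ bounded by the two surfaces (c.f. [2] for the dual picture). A variation $\dot p$ of the surfaces gives the field $\langle v(\pm(p,1)),(\xi,t)\rangle:=\pm\dot p\cdot(\xi-tp)$, and $2\varepsilon(v)$ is again the variation of the induced metric.

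Our main result is

**Theorem 2.1.** *Let $M$ be a compact convex projective $3$-manifold, let $\tau$ be an affine deformation of its holonomy, and let $v$ be a $\tau$-equivariant bending of $\Sigma$. There exists a motion $A$ such that $\tau=\tau_A$, and such that $v(x)=Ax$ at every point $x$ of $\Sigma$ which is not flat.*

**Remark 2.4.** Flat points must be excluded, since every conormal field supported in a flat piece is a bending. When $\Gamma$ is trivial, we recover Pogorelov's theorem for arbitrary closed convex surfaces. When $M$ is closed and hyperbolic, we recover Calabi–Weil rigidity.

We now turn to existence. We say that $\partial M$ is *regular* whenever it is non-empty and each of its components is of one of the following two types. In both cases, we fix in a $\Gamma$-invariant manner one point on each ray concerned, smoothly in the first case.

(1) The component is smooth, with definite second fundamental form. A *regular field* is then a smooth one. If it is equivariant, its strain is a symmetric $2$-tensor over the component.

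(2) The component is triangulated by projective triangles, and no vertex is flat. A *regular field* is then given by one covector $v(x)$ at each vertex $x$ of $\Sigma$, with $\langle v(x),x\rangle=0$. Its strain is the function $[x,y]\mapsto\langle v(y)-v(x),y-x\rangle$ over the set of edges.

**Theorem 2.2.** *Suppose that $\partial M$ is regular. Let $h$ consist of a smooth symmetric $2$-tensor over each smooth component and a real function over the edges of each triangulated component. There exist an affine deformation $\tau$ and a $\tau$-equivariant regular field $v$ with strain $h$. The pair $(\tau,v)$ is unique up to the addition of $(\tau_A,Ax)$, for $A\in\mathfrak m$.*

For surface groups, this yields a projective counterpart of the splitting of the tangent space given by the double parametrisations of [8], [17] and [18].

**Corollary 2.3.** *Suppose that $M=S\times[-1,1]$, where $S$ is closed and orientable of genus $\mathfrak g\geq2$, and that $\partial M$ is smooth with definite second fundamental form. Let $L_\pm$ be the space of classes $[\tau]$ for which the lift of $S\times\{\pm1\}$ admits a smooth, $\tau$-equivariant bending. Then $\dim L_\pm=6\mathfrak g-6$ and*
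$$
H^1(\Gamma,\mathbb R^{3,3})=L_+\oplus L_-.
$$

## 3 - Proof of results.

Throughout, $c$ denotes a positive constant which may change from line to line, and $a\asymp b$ means that $a/b$ is bounded above and below by such constants.

Let $C^*$ be the cone of linear forms which are non-negative over $C$. Following Vinberg [22], define
$$
\varphi(x):=\log\int_{C^*}e^{-\langle\ell,x\rangle}d\ell\qquad\text{and}\qquad g:=\mathrm{Hess}(\varphi).
$$
The function $\varphi$ is smooth and $\Gamma$-invariant over $C$, the form $g$ is positive definite, and $-d\varphi$ takes values in $C^*$. Since $\varphi(tx)=\varphi(x)-4\log t$, dilations are isometries of $g$, and
$$
\langle d\varphi,x\rangle=-4,\qquad g_x(x,x)=4.\tag{5}
$$
We write $|\cdot|$, or $|\cdot|_x$, for the norms that $g$ defines on tensors.

**Lemma 3.1, Benzécri [3].** *There exist $c_0,c_1>0$ such that, for all $x\in C$,*

*(1) the ellipsoid $E_x:=\{y\ :\ |y-x|_x\leq c_0\}$ is contained in $C$;*

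*(2) $g_x/4\leq g_y\leq4g_x$ for all $y\in E_x$; and*

*(3) $|D^3\varphi|_x\leq c_1$.*

Indeed, Benzécri's theorem states that $\mathrm{GL}(V)$ acts cocompactly on the space of pairs $(C,x)$. The derivatives of $\varphi$ are natural under this action and depend continuously on the pair, and the lemma follows. By (1) of the lemma,
$$
|\ell|_x\leq\langle\ell,x\rangle/c_0\qquad\text{for all }\ell\in C^*.\tag{6}
$$

We say that a covariant tensor $T$ over $C$ has *weight $2$* whenever its pull-back under $x\mapsto tx$ is $t^2T$. Fields, their strains, and dilation-invariant maps from $C$ into $\mathfrak m$ all have weight $2$, as do their derivatives. Since $V$ has dimension $4$, the measure $|T|^2\det(g)dx$ is then dilation-invariant. When $T$ is also $\Gamma$-invariant, we may therefore define
$$
\|T\|^2:=\int_N|T|^2\det(g)\,dx,\qquad\text{where}\quad N:=C/(\Gamma\times2^{\mathbb Z}).\tag{7}
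$$
A *defining function* will be a positive, locally Lipschitz, $\Gamma\times\mathbb R_+$-invariant function $R$ over $C$ such that $|d\log R|$ is bounded and, for all $t>0$, the set $\{R\geq t\}$ projects to a compact subset of the interior of $M$.

**Lemma 3.2.** *Let $R$ be a defining function, and let $\delta>0$ be sufficiently small. Let $A:C\to\mathfrak m$ be smooth and dilation-invariant. If $dA$ is $\Gamma$-invariant and $\|R^\delta dA\|<\infty$, then there exists $A_0\in\mathfrak m$ such that $A-A_0$ is $\Gamma$-invariant and $\|R^\delta(A-A_0)\|<\infty$.*

**Proof:** Furnish the tube domain $C+iV$, with coordinates $z=x+iy$, with the hermitian metric for which the product of $\partial_{z_j}$ and $\partial_{z_k}$ is $g_{jk}(x)$. Since $g$ is a Hessian, this metric is Kähler. Imaginary translations, dilations and elements of $\Gamma$ are holomorphic isometries. Let $\mathcal E^{p,q}$ be the space of smooth $(p,q)$-forms of weight $2$ which are invariant under $iV$ and $\Gamma$. This is the space of sections of a vector bundle over the interior of $M$, and we furnish it with the norm (7).

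The operators $\partial$ and $\bar\partial$, and their formal Kähler adjoints $\partial^*$ and $\bar\partial^*$, commute with holomorphic isometries, and so act on these spaces. We claim that they remain formally adjoint for (7). Indeed, the Kähler volume form is a constant multiple of $\det(g)dxdy$, and the pointwise difference $(\bar\partial a,b)-(a,\bar\partial^*b)$ is the divergence of a vector field $W$ which depends sesquilinearly on $a$ and $b$. Since $W$ is independent of $y$,
$$
\big((\bar\partial a,b)-(a,\bar\partial^*b)\big)\det(g)\,dx=d\big(\iota_{W'}\det(g)\,dx\big),
$$
where $W'$ is the $x$-component of $W$. Pull-back under the dilation of ratio $t$ multiplies $W'$ by $t^4$ and $\det(g)dx$ by $t^{-4}$. Both are $\Gamma$-invariant, so the $3$-form on the right descends to $N$. The claim for $\bar\partial$ follows by Stokes' Theorem, and the same argument applies to $\partial$. The Kähler identity $\partial\partial^*+\partial^*\partial=\bar\partial\bar\partial^*+\bar\partial^*\bar\partial$ thus yields
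$$
\|\partial b\|^2+\|\partial^*b\|^2=\|\bar\partial b\|^2+\|\bar\partial^*b\|^2\tag{8}
$$
for every $b$ of compact support in the interior of $M$.

Now let $\iota$ denote contraction with $Z:=\sum x_j\partial_{z_j}$. This vector field is invariant under all of the above isometries and, by (5), $|Z|=2$. On our forms, $\partial=\frac12\sum dz_j\wedge\partial_{x_j}$. Consequently, on a $(p,q)$-form whose coefficients are homogeneous of degree $k$,
$$
\partial\iota+\iota\partial=\tfrac12(p+k).
$$
For $b\in\mathcal E^{2,1}$, we have $p=2$ and $k=-1$. If $b$ has compact support, then
$$
\tfrac12\|b\|^2\leq\|\iota b\|\|\partial^*b\|+\|\iota\partial b\|\|b\|\leq2\|b\|\big(\|\partial^*b\|+\|\partial b\|\big),
$$
so that, by (8),
$$
\|b\|^2\leq32\big(\|\bar\partial b\|^2+\|\bar\partial^*b\|^2\big).\tag{9}
$$
Cut-off functions of the form $\theta(m^{-1}\log R)$ have compact support and gradient $O(1/m)$. Using these together with Friedrichs' mollifiers, we extend (9) to every square integrable $b$ for which the distributions $\bar\partial b$ and $\bar\partial^*b$ are square integrable.

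On the $L^2$-completions, consider the closed, densely defined operator
$$
D:=R^\delta\,\bar\partial\,R^{-\delta}=\bar\partial-\delta(\bar\partial\log R)\wedge,
$$
with its maximal domain. It satisfies $D^2=0$, and differs from $\bar\partial$ by an operator of norm $O(\delta)$. For small $\delta$, it follows from (9) that
$$
\|b\|^2\leq c\big(\|Db\|^2+\|D^*b\|^2\big)
$$
for every $(2,1)$-form $b$ in the domains of both $D$ and $D^*$. By the standard Hilbert space lemma (c.f. Section 1.1 of [10]), this estimate implies that the kernel of $D$ in bidegree $(2,1)$ is equal to the image of $D$.

Finally, identify $A$ with the $(2,0)$-form $\sum A_{jk}dz_j\wedge dz_k$. Then $\bar\partial A$ lies in $\mathcal E^{2,1}$, and its pointwise norm is a constant multiple of $|dA|$. Thus $R^\delta\bar\partial A$ lies in the kernel of $D$, and is equal to $Da$ for some square integrable, $\Gamma$-invariant $a$. The coefficients of $A-R^{-\delta}a$ are holomorphic and independent of $y$, and are therefore constant. Their real parts define the required $A_0$. $\square$

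We now describe $g$ near the boundary. Around every ray of $\Sigma$, there exist linear coordinates $(x_0,\dots,x_3)$, with $x_0>0$ over $\overline C\setminus\{0\}$, an open square $Q\subseteq\mathbb R^2$, a convex, Lipschitz function $f:\overline Q\to\mathbb R$, and a number $s_0>0$, such that the point
$$
(1,x_1,x_2,f(x_1,x_2)+s),\qquad(x_1,x_2)\in\overline Q,
$$
lies in $\Sigma$ for $s=0$ and in $C$ for $0<s\leq s_0$. We call the cone $U$ over those points with $(x_1,x_2)\in Q$ and $0\leq s<s_0$ a *boundary chart*. We take it small enough for its closure to embed in $M$, and we denote $U^1:=U\cap C\cap\{x_0=1\}$. We write $|\cdot|_e$ for the euclidean norm of these coordinates.

Extend $s$ to a dilation-invariant function over $U$, and set
$$
r:=x_0s=x_3-x_0f(x_1/x_0,x_2/x_0).
$$
Wherever it exists, $dr$ is a supporting linear form of $C$, is independent of $x_3$, and satisfies $\langle dr,x\rangle=r$. Upon applying (6) to $dr$, to $dx_0$, and to a basis of $V^*$ contained in $C^*$, we obtain, almost everywhere over $U^1$,
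$$
|ds|\leq cs\qquad\text{and}\qquad g\geq c\Big(\sum_jdx_j^2+\frac{dr^2}{r^2}\Big).\tag{10}
$$
In particular, $|\beta|\leq c|\beta|_e$ over $U^1$ for every covector $\beta$.

No regularity of $f$ is available to bound $g$ sharply from above. The following integral estimate takes the place of such a bound.

**Lemma 3.3.** *Let $\beta:U^1\to V^*$ be measurable, with $|\beta|_e$ bounded and $\langle\beta(x),x\rangle=0$. For all $\delta>0$,*
$$
\int_{U^1}s^{2+2\delta}|\beta|^2\det(g)\,dx_1dx_2dx_3<\infty.\tag{11}
$$

**Proof:** At the point $x\in U^1$, we use the basis $(x,e_1,e_2,e_3)$, whose volume is independent of $x$. The quantity $|\beta|^2\det(g)$ is the cofactor matrix of $g$ evaluated on $\beta=(0,\beta_1,\beta_2,\beta_3)$. Since this matrix is positive definite, it suffices to bound its last three diagonal entries. By Fischer's inequality and (5), the determinant of $g$ over $(x,e_j,e_k)$ is at most $4J_{jk}$, where
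$$
J_{jk}:=\varphi_{jj}\varphi_{kk}-\varphi_{jk}^2.
$$
Thus $|\beta|^2\det(g)\leq c(J_{12}+J_{13}+J_{23})$.

By convexity, $C$ contains a euclidean ball of radius $cs$ about $x$. The linear form $-d\varphi_x$ is non-negative over this ball and equal to $4$ at its centre, so that $|d\varphi|_e\leq c/s$.

Now fix $x_0=1$ and fix the coordinate other than $x_j$ and $x_k$. Then $J_{jk}$ is the Jacobian of the map $(x_j,x_k)\mapsto(\varphi_j,\varphi_k)$. This map is injective, since $\varphi$ is strictly convex, and it sends $\{s\geq t\}$ into a disk of radius $c/t$. Integrating also over the remaining coordinate, we obtain
$$
\int_{U^1\cap\{s\geq t\}}J_{jk}\,dx_1dx_2dx_3\leq ct^{-2}.
$$
The region $\{t\leq s\leq2t\}$ therefore contributes at most $ct^{2\delta}$ to (11), and the result follows upon summing over dyadic values of $t$. $\square$

**Lemma 3.4.** *There exist finitely many boundary charts covering $\partial M$ and a defining function $R$, with $R\asymp s$ over each of these charts, having the following property. Every $\tau$-equivariant bending $v$ extends to a $\tau$-equivariant field $w$ over $C\cup\Sigma$ such that $\|R^\delta\varepsilon(w)\|<\infty$ for all $\delta>0$.*

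**Proof:** Over a boundary chart $U$, let $\pi(x):=x-re_3$ be the vertical projection onto $\Sigma$, and define
$$
\zeta:=\langle v\circ\pi,e_3\rangle/x_0\qquad\text{and}\qquad w_U:=v\circ\pi-r\zeta\,dx_0.
$$
The function $\zeta$ is dilation-invariant and is Lipschitz over $U^1$. The map $w_U$ satisfies (2) and coincides with $v$ along $\Sigma$. Since $v$ is a bending, $\langle d(v\circ\pi),d\pi\rangle=0$ almost everywhere. Since $dx=d\pi+e_3dr$, it follows that
$$
\varepsilon(w_U)=d(x_0\zeta)\,dr-d(r\zeta)\,dx_0=x_0^2\,d\zeta\,ds.\tag{12}
$$

Cover $M$ by finitely many boundary charts and finitely many cones over small balls with closure in $C$. Over each cone $U$ of the second kind, set $s:=1$ and $w_U:=0$. Transport these data by $\Gamma$, using (3) for the fields. This yields a locally finite, invariant cover $(U_j)$ of $C\cup\Sigma$, with functions $s_j$ and fields $w_j$, each of which coincides with $v$ over $\Sigma\cap U_j$. Let $(\chi_j)$ be a subordinate, locally Lipschitz partition of unity which is invariant under dilations and permuted by $\Gamma$, and define
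$$
R:=\sum\chi_js_j\qquad\text{and}\qquad w:=\sum\chi_jw_j.
$$
Then $w$ is a $\tau$-equivariant field extending $v$.

Let $U$ be one of the boundary charts. Only finitely many of the $\chi_j$ are non-zero over $U$. Over the support of each of them in $U^1$, we have $s_j\asymp s$, since both functions are comparable to the euclidean distance to $\partial C$. Over the same set, $|w_j-w_U|_e\leq cs$, since these fields are Lipschitz and agree along $\Sigma$. Thus $R\asymp s$ and, by (10), $|dR|\leq cR$, so that $R$ is a defining function. Furthermore, since $\sum d\chi_j=0$,
$$
\varepsilon(w)=\sum\chi_j\,\varepsilon(w_j)+\sum d\chi_j\,(w_j-w_U).
$$
By (10) and (12), each term on the right is the product of a covector of $g$-norm at most $cs$ with one of the covectors $d\zeta_j$ or $d\chi_j$. These last are bounded in the euclidean norm, and they annihilate $x$, being derivatives of dilation-invariant functions. Lemma 3.3 therefore shows that $U$ makes a finite contribution to $\|R^\delta\varepsilon(w)\|^2$. The remaining charts are relatively compact in the interior of $M$, and this completes the proof. $\square$

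The final preliminary converts Lemma 3.2 into a statement about fields.

**Lemma 3.5.** *Let $R$ and $\delta$ be as in Lemma 3.2, and let $w$ be a $\tau$-equivariant field over $C$ such that $\|R^\delta\varepsilon(w)\|<\infty$. There exists a motion $A_0$ such that $\tau=\tau_{A_0}$ and $\|R^\delta(w-A_0x)\|<\infty$.*

**Proof:** Given a non-negative function $u$ over $C$, let $\overline u(x)$ denote its Lebesgue mean over $E_x$. We first observe that, if $u\det(g)dx$ is invariant under $\Gamma\times\mathbb R_+$, then
$$
\int_N\overline u\,R^{2\delta}\det(g)\,dx\asymp\int_Nu\,R^{2\delta}\det(g)\,dx.\tag{13}
$$
Indeed, by Lemma 3.1, $R$ and $g$ vary by bounded factors over each $E_x$. In addition, the set $\{x:y\in E_x\}$ lies between the $g_y$-balls of radii $c_0/2$ and $2c_0$ about $y$. Thus (13) follows upon exchanging the order of integration.

Write $dw=H+B$, where $H:V\to V^*$ is symmetric and $B$ is skew-symmetric. Then $H$ is the polarisation of $\varepsilon(w)$, whilst $B$ is dilation-invariant and satisfies
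$$
B(\gamma x)=\gamma\cdot B(x)+\tau(\gamma).\tag{14}
$$
Define
$$
A(x):=\int k(x,y)B(y)\,dy,\qquad k(x,y):=\theta\big(|y-x|_x^2\big)\sqrt{\det(g_x)},
$$
where $\theta$ is a smooth, non-negative function supported in $[0,c_0^2[$, normalised so that $\int k\,dy=1$. The map $A$ is smooth and dilation-invariant, and it also satisfies (14). In particular, $dA$ is $\Gamma$-invariant.

Korn's inequality (c.f. [13]) states that, over a euclidean ball, the $L^2$-distance from the derivative of a field to the nearest constant skew-symmetric matrix is at most a constant times the $L^2$-norm of its symmetric part. Applying it to $(E_x,g_x)$, we obtain $A_x\in\mathfrak m$ such that the mean of $|B-A_x|^2$ over $E_x$ is at most $c\,\overline{|H|^2}(x)$. By Lemma 3.1, $k$ and $|D_xk|_x$ are bounded by $c\sqrt{\det(g_x)}$. Since $\int k\,dy=1$ and $\int D_xk\,dy=0$, it follows that
$$
|dA|^2(x)+|A(x)-A_x|_x^2\leq c\,\overline{|H|^2}(x).\tag{15}
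$$
By (13), $\|R^\delta dA\|<\infty$. Let $A_0$ be as in Lemma 3.2. Since $A-A_0$ is $\Gamma$-invariant, (14) yields $\tau=\tau_{A_0}$. Furthermore,
$$
\overline{|B-A_0|^2}\leq c\big(|A-A_0|^2+\overline{|H|^2}\big),
$$
so that, by (13) again, $\|R^\delta(B-A_0)\|<\infty$. Finally, by Euler's identity, $w-A_0x=(H+B-A_0)x$, and the result follows since $|x|_x=2$. $\square$

We are now in a position to prove the results of Section 2.

**Proof of Theorem 2.1:** Let $R$ and $w$ be as in Lemma 3.4, and choose $\delta<1/2$ as in Lemma 3.2. By Lemma 3.5, $\tau=\tau_A$ for some motion $A$. Upon subtracting $Ax$ from $v$ and $w$, we may suppose that both are $\Gamma$-invariant and that $\|R^\delta w\|<\infty$. It remains to show that $v$ vanishes at every non-flat point of each of the boundary charts $U$ of Lemma 3.4.

We first show that $v$ is conormal. For every non-zero covector $\beta$, the quantity $|\beta|^2\det(g)$ is, up to a fixed factor, equal to $|\beta|_e^2$ times the euclidean determinant of the restriction of $g$ to $\mathrm{Ker}(\beta)$. It is therefore monotone in $g$, and (10) yields, over $U^1$,
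$$
|w|^2\det(g)\geq c\,s^{-2}|w\wedge dr|_e^2.
$$
By Fubini's Theorem, for almost every $(x_1,x_2)\in Q$,
$$
\int_0^{s_0}s^{2\delta-2}|w\wedge dr|_e^2\,ds<\infty.
$$
Along each such vertical segment, $dr$ is constant and $w$ tends to $v$ as $s$ tends to zero. Since $s^{2\delta-2}$ is not integrable, $v\wedge dr=0$ almost everywhere.

We now view $v$ as a function over $Q$, with components $(v_0,v_1,v_2,\zeta)$. Since $\langle dr,e_3\rangle=1$, we have shown that, almost everywhere,
$$
v=\zeta\,dr,\qquad\text{and in particular}\qquad(v_1,v_2)=-\zeta\nabla f.\tag{16}
$$
By continuity, $|v|_e\leq c|\zeta|$ everywhere. Over the open set $\{\zeta\neq0\}$, (16) shows that $\nabla f$ is locally Lipschitz. For every $\xi\in\mathbb R^2$, the vanishing of the strain then gives, almost everywhere over this set,
$$
0=\partial_\xi(\xi_1v_1+\xi_2v_2)+\partial_\xi\zeta\,\partial_\xi f=-\zeta\,\partial_\xi^2f.
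$$
Thus $f$ is locally affine over $\{\zeta\neq0\}$. Every point at which $v$ does not vanish is therefore flat, and this completes the proof. $\square$

**Proof of Theorem 2.2:** Let $\mathcal F$ be the space of pairs $(\tau,v)$, with $v$ regular and $\tau$-equivariant, modulo the pairs $(\tau_A,Ax)$. Let $\mathcal S$ be the space of data $h$. We must show that $\varepsilon:\mathcal F\to\mathcal S$ is bijective.

Suppose that a regular field has zero strain. Over a triangulated component, we then have $\langle v(x),y\rangle+\langle v(y),x\rangle=0$ for any two vertices $x$ and $y$ of the same triangle. The linear extension of $v$ over the cone of each triangle is therefore a bending. Neither the vertices nor the points of the smooth components are flat, so injectivity follows by Theorem 2.1.

Let $\mathcal F_0$ be the space of $\Gamma$-invariant regular fields. We claim that $\varepsilon:\mathcal F_0\to\mathcal S$ has finite index equal to $3\chi(\partial M)$. A triangulated component with $n_0$ vertices and $n_1$ edges contributes $3n_0-n_1$, which is three times its Euler characteristic. Over a smooth component, set $\eta:=\langle v,dx\rangle$. In local coordinates,
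$$
\varepsilon(v)_{ij}=\tfrac12(\partial_i\eta_j+\partial_j\eta_i)-\langle v,\partial_i\partial_jx\rangle.
$$
The fields with $\eta=0$ are the conormal ones, and $\varepsilon$ sends them bijectively onto the multiples by smooth functions of the second fundamental form $\mathrm{II}$. Modulo these two subspaces, $\varepsilon$ becomes a first-order operator in $\eta$ with the same principal symbol as the conformal Killing operator of $\mathrm{II}$. It is thus elliptic and, by the Riemann–Roch Theorem, its index is again three times the Euler characteristic. This proves the claim.

Denote $b_i:=\dim H^i(\Gamma,\mathfrak m)$. The sequence
$$
0\to H^0(\Gamma,\mathfrak m)\to\mathcal F_0\to\mathcal F\to H^1(\Gamma,\mathfrak m)\to0
$$
is exact. Indeed, it is exact on the left because the points at which regular fields are defined span $V$, and on the right by a partition of unity. The index of $\varepsilon$ over $\mathcal F$ is therefore
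$$
3\chi(\partial M)+b_1-b_0.\tag{17}
$$
However, $\chi(\partial M)=2\chi(M)$ and, since $M$ is aspherical with non-empty boundary, $6\chi(M)=b_0-b_1+b_2$. The index is thus equal to $b_2\geq0$. Since $\varepsilon$ is injective, its index is also non-positive. It follows that $b_2=0$ and that $\varepsilon$ is surjective. $\square$

**Proof of Corollary 2.3:** We have just seen that $b_2=0$. Since $\mathfrak m$ is self-dual, Poincaré duality over $S$ yields $b_0=0$, so that $b_1=12\mathfrak g-12$. The computation of (17), applied to one boundary component, shows that its equivariant bendings, modulo motions, form a space of dimension at least $3\chi(S)+b_1=6\mathfrak g-6$.

This space injects into $H^1(\Gamma,\mathfrak m)$. Indeed, an invariant bending of one component extends by zero to the other, and then vanishes by Theorem 2.1. Thus $\dim L_\pm\geq6\mathfrak g-6$. Finally, every class in $L_+\cap L_-$ is represented by a cocycle for which the whole of $\Sigma$ has an equivariant bending. By Theorem 2.1, this class is zero, and the result follows by counting dimensions. $\square$

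## A - Bibliography.

[1] Akagawa S., Vanishing theorems of $L^2$-cohomology groups on Hessian manifolds, arXiv:1702.06678

[2] Barbot T., Fillastre F., Quasi-Fuchsian co-Minkowski manifolds, arXiv:1801.10429

[3] Benzécri J. P., Sur les variétés localement affines et localement projectives, *Bull. Soc. Math. France*, **88**, (1960), 229–332

[4] Chen Q., Schlenker J. M., The geometric data on the boundary of convex subsets of hyperbolic manifolds, arXiv:2210.11782

[5] Danciger J., Guéritaud F., Kassel F., Convex cocompact actions in real projective geometry, arXiv:1704.08711

[6] Dular B., Schlenker J. M., Convex co-compact hyperbolic manifolds are determined by the induced metric on the boundary of their convex core, arXiv:2612.00396

[7] Fillastre F., Prosanov R., Polyhedral surfaces in flat (2+1)-spacetimes and balanced cellulations on hyperbolic surfaces, arXiv:2312.14266

[8] Fillastre F., Smith G., A note on invariant constant curvature immersions in Minkowski space, *Geom. Dedicata*, **206**, (2020), 75–82

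[9] Gromov M., Kähler hyperbolicity and $L_2$-Hodge theory, *J. Diff. Geom.*, **33**, (1991), 263–292

[10] Hörmander L., $L^2$ estimates and existence theorems for the $\bar\partial$ operator, *Acta Math.*, **113**, (1965), 89–152

[11] Izmestiev I., Projective background of the infinitesimal rigidity of frameworks, arXiv:0804.2694

[12] Labourie F., Métriques prescrites sur le bord des variétés hyperboliques de dimension 3, *J. Diff. Geom.*, **35**, (1992), no. 3, 609–626

[13] Nitsche J. A., On Korn's second inequality, *RAIRO Anal. Numér.*, **15**, (1981), 237–248

[14] Pogorelov A. V., *Extrinsic geometry of convex surfaces*, Translations of Mathematical Monographs, **35**, Amer. Math. Soc., (1973)

[15] Prosanov R., Hyperbolic 3-manifolds with boundary of polyhedral type, arXiv:2210.17271

[16] Prosanov R., Polyhedral surfaces in anti-de Sitter (2+1)-spacetimes, arXiv:2510.09313

[17] Prosanov R., Schlenker J. M., Smith G., On (2,1)-dimensional anti-de Sitter spacetimes with convex boundary, arXiv:2610.05506

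[18] Schlenker J. M., Hyperbolic manifolds with convex boundary, *Invent. Math.*, **163**, (2006), 109–169

[19] Shima H., Vanishing theorems for compact Hessian manifolds, *Ann. Inst. Fourier*, **36**, (1986), no. 3, 183–205

[20] Smith G., On the Weyl problem in Minkowski space, *Int. Math. Res. Not. IMRN*, (2021)

[21] Tamburelli A., Euler characteristic and flat cohomology of convex projective 4-manifolds, arXiv:2610.31085

[22] Vinberg E. B., The theory of convex homogeneous cones, *Trans. Moscow Math. Soc.*, **12**, (1963), 340–403
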